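\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumerate,esint}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\Yp}{\mathcal Y_p}
\newcommand{\Cp}{\mathcal C_p}
\newcommand{\V}{\mathcal V}
\newcommand{\leb}{\mathcal L^N}
\newcommand{\rnp}{\R^{N\times N}_+}
\newcommand{\wk}{\rightharpoonup}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\d}{\,\mathrm d}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\mult}{mult}
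\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cav}{cav}

\title[Quasiconvexity under subcritical coercivity]{Quasiconvexity and relaxation in nonlinear elasticity\\ under subcritical coercivity assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study elastic energies that blow up under extreme compression and have growth exponent $N-1<p<N$, so that deformations may be discontinuous. No polyconvexity is assumed. In the class of deformations without cavitation of Barchiesi, Henao and Mora-Corral, and for logarithmic blow-up, we prove that weak lower semicontinuity is equivalent to quasiconvexity and that the relaxed energy is given by the quasiconvex envelope. When cavitation is allowed and local interpenetration is not, we prove the corresponding results for every doubling rate of blow-up. We deduce existence of minimizers, and of quasistatic evolutions in magnetoelasticity, for densities that need not be polyconvex. The main tool is a cut-off, valid in every dimension, which preserves the admissible class and controls the Jacobian determinant.
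\end{abstract}
\maketitle

\section{Introduction}

Rubber-like solids are hard to compress and easy to stretch. In hyperelasticity, the first property is expressed by an energy density that diverges as volumes shrink to zero, and the second by a small growth exponent $p$. When $p$ is smaller than the dimension $N$, deformations of finite energy can be discontinuous and can open cavities \cite{ball82}.

For a body $\Omega\subset\R^N$ and a deformation $y\colon\Omega\to\R^N$ with $\det Dy>0$, the elastic energy is
\begin{equation}\label{eq:I}
I(y)\coloneqq\int_\Omega W(Dy)\d x .
\end{equation}
A typical density is comparable to $|F|^p+(\det F)^2-\log\det F$. Terms of this kind also govern the models of magnetoelasticity and nematic elastomers in \cite{bhm,bresciani}.

For densities of standard growth, \eqref{eq:I} is weakly lower semicontinuous exactly when $W$ is quasiconvex \cite{acerbi.fusco,morrey}. The proof joins a weakly converging sequence to its limit across a thin layer. This interpolation ignores the sign of the Jacobian, so in elasticity it yields maps of infinite energy. The existence theory therefore relies on the stronger condition of polyconvexity \cite{ball77}, and its extension to quasiconvex densities is the first of Ball's open problems \cite{ball02}. The same obstacle affects materials that form microstructure, whose effective density is expected to be a quasiconvex envelope.

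Let us recall the closest results. In the range $N-1<p<N$, Ball and Murat \cite{ball.murat} showed that fine cavitation can destroy lower semicontinuity. M\"uller and Spector \cite{ms} restored it for polyconvex densities by means of a surface energy and the invertibility condition (INV). Barchiesi, Henao and Mora-Corral \cite{bhm} worked instead in a class $\Yp$ that excludes cavitation, and Bresciani \cite{bresciani} constructed magnetoelastic evolutions in that class, again under a polyconvexity assumption. On the side of relaxation, Conti and Dolzmann \cite{conti.dolzmann} proved that the quasiconvex envelope gives an upper bound. Their lower bound, like that of Mora-Corral and Oliva \cite{mco} in $\Yp$, assumes that the envelope is polyconvex. Orientation-preserving cut-offs have been built in the plane for bi-Lipschitz and quasiconformal maps \cite{bk2,bk}, and planar lower semicontinuity theorems hold under principal quasiconvexity \cite{afgkk}. For $p<N$, Koumatos, Rindler and Wiedemann \cite{krw} correct the sign of the Jacobian by convex integration. Their maps may interpenetrate, and the constraint is lost in the limit.

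Here we remove polyconvexity from the subcritical theory, for all $N\ge2$ and $N-1<p<N$. Our main result, Theorem \ref{thm:relax}, identifies the relaxation of $I$ with the integral of the quasiconvex envelope and shows that $I$ is lower semicontinuous if and only if $W$ is quasiconvex. As in \cite{ball.murat}, quasiconvexity is tested on the admissible maps themselves. The theorem covers two settings. The first is the class $\Yp$, with a blow-up of logarithmic type. The second is a class $\Cp$ that allows cavitation, with any doubling blow-up such as $(\det F)^{-s}$. There the theorem gives the effective energy of a cavitating solid as a cell formula over (INV) maps. For every doubling blow-up we also characterize lower semicontinuity along sequences whose Jacobians converge weakly (Theorem \ref{thm:stable}). This applies to the models of \cite{ms} and \cite{bresciani}.

Everything rests on the cut-off in Theorem \ref{thm:cutoff}. Instead of interpolating, we pull the deformation back along an immersion of a punctured boundary layer. This produces smaller and smaller copies of the deformation, which attain the identity at the boundary. The idea comes from Kirby's torus trick \cite{kirby} and from its hyperbolic version due to Sullivan \cite{sullivan}. In those works the punctures are filled by the Schoenflies theorem, whose proof composes a map with its inverse and thus loses integrability. We fill them differently. Since $p<N$, a puncture can be collapsed to a point at finite cost, as in Ball's radial solutions \cite{ball82}. This opens a cavity of irregular shape, which we then flatten by a map whose Jacobian vanishes on it. Flattening is the only step that needs logarithmic blow-up.

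Some questions remain open. We do not know whether quasiconvexity in $\Yp$ suffices for power-type blow-up, where we need the stable version of Definition \ref{def:stable}. We do not know whether smooth test maps define the same envelopes. The incompressible case and the exponent $p=N-1$ are not treated.

Section \ref{sec:prelim} introduces the two classes of deformations. Section \ref{sec:static} contains the cut-off and the static results, and Section \ref{sec:quasistatic} treats evolutions. The immersion is constructed in the Appendix.

\section{Preliminaries}\label{sec:prelim}

Throughout, $N\ge2$, $N-1<p<N$, and $\Omega\subset\R^N$ is bounded and open. We write $x=(x',x_N)$, $B_r=B(0,r)$, and $|A|=\leb(A)$. Matrices with positive determinant form the set $\rnp$, and $\adj F=(\cof F)^\top$. Constants $c,C>0$ may depend on $N$, $p$ and the energy density.

\subsection{Multiplicity and degree}
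Let $y\in W^{1,p}(\Omega;\R^N)$ with $\det Dy>0$ almost everywhere. Let $\mult(y,A,\xi)$ count the points of approximate differentiability in $A$ that are mapped to $\xi$. Federer's formula states that
\begin{equation}\label{eq:area}
\int_A\psi(y)\det Dy\d x=\int_{\R^N}\psi\,\mult(y,A,\cdot)\d\xi
\end{equation}
for Borel $\psi\ge0$. In particular, preimages of null sets are null.

Let $\V$ be the space of bounded fields $g\in C^1(\R^N;\R^N)$ with bounded gradient, and let $\V_+\coloneqq\{g\in\V:\dv g\ge0\}$. Every $\psi\in C^1_c(\R^N)$ is the divergence of a field in $\V$, obtained by integrating in $\xi_1$.

Fix $a\in\R^N$. For almost every $r$ with $\partial B(a,r)\subset\Omega$, the trace of $y$ on this sphere is of class $W^{1,p}$, hence continuous. Its image is null, and its degree $d_r\coloneqq\deg(y,B(a,r),\cdot)$ vanishes outside the convex hull of the image. Moreover \cite[Section 2]{ms},
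\[
\int_{\partial B(a,r)}g(y)\cdot(\cof Dy)\nu\d\mathcal H^{N-1}=\int_{\R^N}d_r\dv g\d\xi\qquad\text{for all }g\in\V .
\]
For $g\in\V$ and Lipschitz $\varphi$ with compact support in $\Omega$, we set
\[
\mu_y(\varphi,g)\coloneqq-\int_\Omega g(y)\cdot(\cof Dy)D\varphi\d x .
\]
For radial $\varphi(x)=\psi(|x-a|)$, it follows that
\begin{equation}\label{eq:radial}
\mu_y(\varphi,g)=-\int_0^\infty\psi'(r)\int_{\R^N}d_r\dv g\d\xi\d r .
\end{equation}
If $y_j\wk y$ in $W^{1,p}$, the cofactors converge weakly in $L^{p/(N-1)}$, so $\mu_{y_j}(\varphi,g)\to\mu_y(\varphi,g)$.

\subsection{Admissible deformations}

\begin{definition}
Let $y\in W^{1,p}(\Omega;\R^N)$ with $\det Dy>0$ almost everywhere. We write $y\in\Yp(\Omega)$ if $\det Dy\in L^1(\Omega)$ and
\begin{equation}\label{eq:div}
\mu_y(\varphi,g)=\int_\Omega\varphi\,(\dv g)(y)\det Dy\d x\qquad\text{for all $\varphi$ and all }g\in\V .
\end{equation}
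We write $y\in\Cp(\Omega)$ if $\mu_y(\varphi,g)\ge0$ for all $\varphi\ge0$ and $g\in\V_+$.
\end{definition}

By truncation, \eqref{eq:div} is equivalent to the same identity for compactly supported $g$, so $\Yp$ is the class used in \cite{bhm,bresciani}. Clearly $\Yp\subset\Cp$. By partitions of unity, both conditions are local.

\begin{lemma}[Monotonicity of the degree]\label{lem:degree}
A map $y\in W^{1,p}(\Omega;\R^N)$ with $\det Dy>0$ almost everywhere belongs to $\Cp(\Omega)$ if and only if $d_r\ge0$ for every $a\in\Omega$ and almost every $r<\dist(a,\partial\Omega)$. In that case,
\begin{equation}\label{eq:subdiv}
\mu_y(\varphi,g)\ge\int_\Omega\varphi\,(\dv g)(y)\det Dy\d x\qquad\text{for }\varphi\ge0,\ g\in\V_+ .
\end{equation}
Moreover, for each $a\in\R^N$ and all radii $s<r$ outside a null set, we have almost everywhere
\begin{equation}\label{eq:mult}
\mult(y,B(a,r),\cdot)\le d_r,\qquad d_s+\mult(y,B(a,r)\setminus B(a,s),\cdot)\le d_r,
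\end{equation}
provided that the closed ball, respectively the closed annulus, lies in $\Omega$.
\end{lemma}

We call the radii outside this null set \emph{regular}.

\begin{proof}
Let $g\in\V_+$. If the degrees are nonnegative, \eqref{eq:radial} shows that the convolutions of $\mu_y(\cdot,g)$ with radially decreasing mollifiers are nonnegative. Hence $y\in\Cp$.

Conversely, let $y\in\Cp$. Then $\mu_y(\cdot,g)$ is a Radon measure $\mu^g$. By \eqref{eq:radial}, for almost all radii,
\[
\mu^g(B(a,r))=\int d_r\dv g\d\xi,\qquad \mu^g(B(a,r)\setminus B(a,s))=\int(d_r-d_s)\dv g\d\xi .
\]
Letting $\dv g$ run through a countable dense family of nonnegative functions in $C^1_c$ gives $d_r\ge0$.

For almost every $a$, the maps $(y(a+r\,\cdot)-y(a))/r$ converge uniformly on $\partial B_1$ to the linear map $F=Dy(a)$ along a set of radii of density one at zero \cite{gz}. For these radii, $d_r=1$ on $y(a)+rF(B_{1-o(1)})$, while $d_r\ge0$ elsewhere. So the density of $\mu^g$ at $a$ is at least $(\dv g)(y(a))\det F$, which is \eqref{eq:subdiv}. Applying \eqref{eq:subdiv} to balls and annuli and using \eqref{eq:area}, we get \eqref{eq:mult}.
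\end{proof}

\begin{remark}[Condition (INV)]\label{rem:inv}
Maps with positive Jacobian that satisfy (INV) have $d_r\in\{0,1\}$ \cite[Lemma 3.5]{ms}, so they belong to $\Cp$. Conversely, let $y$ be locally of class $\Cp$ on $\R^N$ and affine outside a compact set. Then $d_R\le1$ for large $R$. By \eqref{eq:mult}, almost every point of $B(a,r)$ is mapped into $\{d_r=1\}$ and almost every other point into $\{d_r=0\}$. This is condition (INV).
\end{remark}

\subsection{Compositions and weak convergence}
Let $\Psi$ be an orientation-preserving, locally bi-Lipschitz homeomorphism, and let $\Phi$ be of class $C^2$. The chain rule gives
\begin{equation}\label{eq:chain}
\mu_{y\circ\Psi}(\varphi\circ\Psi,g)=\mu_y(\varphi,g),\qquad
\mu_{\Phi\circ y}(\varphi,g)=\mu_y(\varphi,g^\Phi),\qquad g^\Phi\coloneqq(\adj D\Phi)\,g\circ\Phi ,
\end{equation}
and $\dv g^\Phi=\det D\Phi\,(\dv g)\circ\Phi$.

Thus the conditions defining $\Yp$ and $\Cp$ are invariant under $y\mapsto y\circ\Psi$. They are also invariant under $y\mapsto\Phi\circ y$ when $\Phi$ is an orientation-preserving diffeomorphism of a ball $B$ and $y$ takes values in a ball $B'\subset\subset B$. To see this, it suffices to extend $g^\Phi|_{B'}$ to a field in $\V$, lying in $\V_+$ if $g$ does. We multiply $g^\Phi$ by a cut-off equal to one near $\overline{B'}$. Then we add a large multiple of a radial field in $\V_+$ that vanishes on $B'$ and has positive divergence outside $\overline{B'}$.

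\begin{lemma}[Uniform convergence]\label{lem:uniform}
If $(u_n)\subset\Cp(B_1)$ and $u_n\wk\id$ in $W^{1,p}$, then $u_n\to\id$ in $L^\infty_{\rm loc}(B_1)$.
\end{lemma}

\begin{proof}
Let $B(a,2r)\subset\subset B_1$. By Fubini's theorem, there are regular radii $r_n\in(r,2r)$ such that $u_n-\id$ is bounded in $W^{1,p}(\partial B(a,r_n))$ and tends to zero in $L^p(\partial B(a,r_n))$. Since $p>N-1$, it tends to zero uniformly on these spheres. By \eqref{eq:mult}, for large $n$ almost all of $B(a,r)$ is mapped into $B(a,3r)$. Thus $|u_n-\id|\le4r$ there. We conclude by covering compact sets with finitely many small balls.
\end{proof}

\section{Static setting}\label{sec:static}

We first state the relaxation theorem. We then construct the cut-off, prove the theorem, and turn to the existence of minimizers.

\subsection{The static model}
Let $\gamma\colon(0,\infty)\to[1,\infty)$ be convex, with
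\begin{equation}\label{eq:gamma}
\lim_{t\to0^+}\gamma(t)=+\infty,\qquad \gamma(2t)+\gamma(t/2)\le C\gamma(t).
\end{equation}
We set $\Theta(F)\coloneqq|F|^p+\gamma(\det F)$. The density $W\colon\rnp\to[0,\infty)$ is continuous and satisfies
\begin{equation}\label{eq:growth}
c\,\Theta(F)-C\le W(F)\le C\,\Theta(F).
\end{equation}
By \eqref{eq:gamma}, $\Theta(AFB)\le C\Theta(F)$ when $A$ and $B$ range in a compact subset of $\rnp$. We consider two settings.
\begin{enumerate}
\item[(Y)] \textbf{Cavitation excluded:} $\A=\Yp$, and $\gamma$ also satisfies
\begin{gather}
\lim_{t\to+\infty}\gamma(t)/t=+\infty,\label{eq:super}\\
\gamma(t^2)\le C\gamma(t)\quad\text{for }0<t\le1.\label{eq:log}
\end{gather}
\item[(C)] \textbf{Cavitation allowed:} $\A=\Cp$, with no further assumption.
\end{enumerate}
The functions $t^2-\log t+1$ and $t^2+(\log t)^2+1$ are allowed in both settings, and $t^2+t^{-s}$ with $s>0$ is allowed in (C).

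\begin{definition}[Quasiconvex envelope]
For $F\in\rnp$, let $\mathcal T_\A(F)$ consist of the maps $\phi\in\A(B_1)$ with $\phi(x)=Fx$ outside a compact subset of $B_1$. We define
\[
Q_\A W(F)\coloneqq\inf_{\phi\in\mathcal T_\A(F)}\fint_{B_1}W(D\phi)\d x,\qquad I^*(y)\coloneqq\int_\Omega Q_\A W(Dy)\d x .
\]
The density $W$ is \emph{$\A$-quasiconvex} if $Q_\A W=W$.
\end{definition}

The following is the main result of the paper.

\begin{theorem}[Relaxation and lower semicontinuity]\label{thm:relax}
Assume \eqref{eq:gamma}--\eqref{eq:growth} and either \emph{(Y)} or \emph{(C)}.
\begin{enumerate}[(i)]
\item If $(y_j)\subset\A(\Omega)$, $y_j\wk y$ in $W^{1,p}$ and $\liminf I(y_j)<\infty$, then $y\in\A(\Omega)$ and $I^*(y)\le\liminf I(y_j)$.
\item For every $y\in\A(\Omega)$ there is $(y_j)\subset\A(\Omega)$ with $y_j-y\in W^{1,p}_0$, $y_j\wk y$ in $W^{1,p}$ and $I(y_j)\to I^*(y)$.
\item The functional $I^*$ is sequentially weakly lower semicontinuous on $\A(\Omega)$. The functional $I$ has this property if and only if $W$ is $\A$-quasiconvex.
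\end{enumerate}
\end{theorem}

We first record some properties of the envelope. Put $\gamma_*\coloneqq\gamma$ in setting (Y) and $\gamma_*(t)\coloneqq\min_{s\le t}\gamma(s)$ in setting (C). Then $\gamma_*$ is convex and satisfies \eqref{eq:gamma}. Let $\Theta_*(F)\coloneqq|F|^p+\gamma_*(\det F)$.

\begin{lemma}[Properties of the envelope]\label{lem:envelope}
The function $Q_\A W$ is upper semicontinuous, $Q_\A W\le W$, and $c\Theta_*-C\le Q_\A W\le C\Theta_*$. If $G\subset\subset B_1$ is a smooth domain, then
\[
\inf\Big\{\int_GW(D\phi)\d x:\ \phi\in\A(B_1),\ \phi(x)=Fx\text{ outside }G\Big\}=|G|\,Q_\A W(F).
\]
The infimum does not change if $\phi(x)=Fx$ outside a compact subset of $G$.
\end{lemma}

\begin{proof}
For a test map $\phi$ of finite energy, $\int W(AD\phi)\to\int W(D\phi)$ as $A$ tends to the identity, by dominated convergence. This gives upper semicontinuity. The statements on $G$ follow by packing finitely many disjoint rescaled copies of $\overline G$ into $B_1$, or of $\overline{B_1}$ into $G$, up to a set of small measure.

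Test maps satisfy $\fint D\phi=F$. They satisfy $\fint\det D\phi=\det F$ in setting (Y), and $\fint\det D\phi\le\det F$ in setting (C) by \eqref{eq:mult}. Jensen's inequality gives the lower bound. The upper bound is clear in (Y). In (C), take $s\le\det F$ with $\gamma(s)=\gamma_*(\det F)$ and let $\sigma\coloneqq s/\det F$. The radial map $\Psi(x)=(1-\sigma+\sigma|x|^N)^{1/N}x/|x|$ on $B_1$, extended by the identity, is of class $\Cp$. It has $\det D\Psi=\sigma$ and $|D\Psi|\le C/|x|$ on $B_1$. Testing with a rescaling of $F\Psi$ completes the proof.
\end{proof}

\subsection{Cut-off}
Fix a smooth domain $G\subset\subset B_1$ with $0\in G$ whose boundary is diffeomorphic to the torus $\T\coloneqq\R^{N-1}/\Z^{N-1}$. For $N=2$ it is a disc, and for $N=3$ a solid torus. Let $H$ be either $G$ or $B_1\setminus\overline G$.

\begin{theorem}[Cut-off]\label{thm:cutoff}
Assume \eqref{eq:gamma} and either \emph{(Y)} or \emph{(C)}. For all $M,\eps>0$ there is a collar $L\subset H$ of $\partial G$, with $L\subset\subset B_1$, that has the following property. Let $(u_n)\subset\A(B_1)$ satisfy $u_n\wk\id$ in $W^{1,p}$ and
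\[
\limsup_{n\to\infty}\int_K\Theta(Du_n)\d x\le M|K|\qquad\text{for every compact }K\subset B_1 .
\]
Then, for all large $n$, there is $z_n\in\A(B_1)$ such that
\[
z_n=\id\ \text{ in }B_1\setminus H,\qquad z_n=u_n\ \text{ in }H\setminus L,\qquad \int_L\Theta(Dz_n)\d x\le\eps .
\]
\end{theorem}

The proof uses two lemmas. The first extends a deformation across a hole.

\begin{lemma}[Filling a hole]\label{lem:fill}
Assume \eqref{eq:gamma} and either \emph{(Y)} or \emph{(C)}, and let $S\coloneqq\{1<|x|<8\}$. Let $u\in\A(S)$ satisfy $|u-\id|\le1/4$ almost everywhere and $\int_S\Theta(Du)\d x\le M$. Then there is $w\in\A(B_8)$ with
\[
w=u\ \text{ in }\{6<|x|<8\},\qquad |w|\le C,\qquad \int_{B_8}\Theta(Dw)\d x\le C(M).
\]
\end{lemma}

\begin{proof}
\textbf{Step 1 (Choice of a sphere).}
Let $d_r$ be the degree of $u$ on $\partial B_r$, where $r$ is regular. By homotopy, $d_r=1$ on $B_{r-1/4}$ and $d_r=0$ outside $\overline{B_{r+1/4}}$. By \eqref{eq:mult}, $d_r$ is nondecreasing in $r$. Comparing with one regular radius below $r-1/2$ and one above $r+1/2$, we obtain $0\le d_r\le1$ for $2<r<7$.

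Since $p<N$, Fubini's theorem provides a regular radius $t\in(2,3)$ such that
\begin{equation}\label{eq:radius}
\int_{\partial B_t}|Du|^p\d\mathcal H^{N-1}+\int_{S\setminus B_t}(|x|-t)^{-p/N}|Du|^p\d x\le CM .
\end{equation}
We may also assume that the monotone function $r\mapsto\int d_r\d\xi$ is continuous at $t$. Then $d_r\to d_t$ in $L^1$ as $r\downarrow t$ through regular radii. Set $Y\coloneqq\{d_t=1\}$ and $A\coloneqq B_6\setminus\overline{B_t}$. By \eqref{eq:mult},
\begin{equation}\label{eq:avoid}
\mult(u,A,\cdot)\le1-\chi_Y\qquad\text{almost everywhere.}
\end{equation}

\textbf{Step 2 (Collapsing the hole).}
Let $\sigma\coloneqq1-(t/4)^N\in[7/16,1]$. Define
\[
\Psi(x)\coloneqq(t^N+\sigma|x|^N)^{1/N}\frac{x}{|x|}\quad\text{for }0<|x|\le4,\qquad \Psi(x)\coloneqq x\quad\text{for }|x|\ge4 .
\]
This is a locally bi-Lipschitz homeomorphism from $B_8\setminus\{0\}$ onto $B_8\setminus\overline{B_t}$. Its Jacobian equals $\sigma$ or $1$, and $|D\Psi|\le C/|x|\le C(|\Psi|-t)^{-1/N}$. Put $w_0\coloneqq u\circ\Psi$. Changing variables and using \eqref{eq:radius}, we get $\int_{B_8}\Theta(Dw_0)\d x\le CM$. Points are removable, so $w_0\in W^{1,p}(B_8;\R^N)$.

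Let $\eta_h$ be a radially decreasing cut-off equal to one on $B_h$ and supported in $B_{2h}$, with $|D\eta_h|\le C/h$. The gradient of $(\varphi-\varphi(0))\eta_h$ is bounded uniformly in $h$, and $\cof Dw_0$ is integrable. Hence
\[
\mu_{w_0}(\varphi\eta_h,g)=\varphi(0)\,\mu_{w_0}(\eta_h,g)+o(1)\qquad\text{as }h\to0 .
\]
By \eqref{eq:radial}, $\mu_{w_0}(\eta_h,g)$ is an average of $\int d_r\dv g\d\xi$ over radii $r>t$ that tend to $t$. Therefore
\begin{equation}\label{eq:cavity}
\mu_{w_0}(\varphi,g)=\lim_{h\to0}\mu_{w_0}(\varphi(1-\eta_h),g)+\varphi(0)\int_Y\dv g\d\xi .
\end{equation}
By \eqref{eq:chain}, $w_0$ is of class $\A$ away from the origin. So \eqref{eq:cavity} gives $w_0\in\Cp(B_8)$, and in setting (C) we take $w\coloneqq w_0$.

From now on we assume (Y). Then \eqref{eq:cavity} reads
\begin{equation}\label{eq:cavityY}
\mu_{w_0}(\varphi,g)=\int_{B_8}\varphi\,(\dv g)(w_0)\det Dw_0\d x+\varphi(0)\int_Y\dv g\d\xi .
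\end{equation}

\textbf{Step 3 (Flattening the cavity).}
The set $K\coloneqq Y\cup u(\partial B_t)\subset\overline{B_{13/4}}$ is compact and $\partial K\subset u(\partial B_t)$. Let $\kappa\coloneqq\min\{\dist(\cdot,K),1\}$. For $k\ge3$, let $f_k$ be a mollification at scale $2^{-k-1}$ of the characteristic function of $\{\kappa>2^{-k}\}$, and put
\[
f\coloneqq\sum_{k\ge3}8^{-k}f_k\Big/\sum_{k\ge3}8^{-k}.
\]
Then $\|f\|_{C^2}\le C$ and $c\kappa^3\le f\le1$. Also $f=0$ on $K$ and $f=1$ outside $B_{7/2}$. Let $\zeta$ be smooth and nondecreasing, with $\zeta=0$ on $(-\infty,7/2]$ and $\zeta=1$ on $[4,\infty)$. Define
\[
\Phi(\xi)\coloneqq\Big(\xi',\ \xi_N-\int_{-\infty}^{\xi_N}(1-f)(\xi',s)\d s+\zeta(\xi_N)\int_\R(1-f)(\xi',s)\d s\Big).
\]
This map equals the identity outside $B_{11/2}$ and has $\|D\Phi\|_{C^1}\le C$. Moreover, $\det D\Phi\ge f$ everywhere and $\det D\Phi=0$ on $K$.

Set $w\coloneqq\Phi\circ w_0$. Then $w=u$ for $|x|>6$. By \eqref{eq:avoid} and since $u(\partial B_t)$ is null, $w_0\notin K$ almost everywhere. Hence $\det Dw>0$ almost everywhere. Now apply \eqref{eq:cavityY} to the field $g^\Phi$, whose divergence vanishes on $Y$. By \eqref{eq:chain}, we obtain \eqref{eq:div} for $w$. So $w\in\Yp(B_8)$.

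\textbf{Step 4 (Energy estimate).}
Clearly $|Dw|\le C|Dw_0|$. Convexity and \eqref{eq:log} give, for $0<s\le1$, $\tau>0$ and $\alpha>0$,
\begin{equation}\label{eq:logs}
\gamma(s\tau)\le C(\gamma(s)+\gamma(\tau)),\qquad \gamma(s^\alpha)\le C_\alpha\gamma(s),\qquad \gamma(s)\le C_\alpha s^{-\alpha}.
\end{equation}
Indeed, $s\tau$ lies between $\min\{s,\tau\}^2$ and $\max\{1,\tau\}$, and iterating \eqref{eq:log} shows that $\gamma$ grows at most like a power of $|\log s|$ near zero. It follows that $\gamma(\det Dw)\le C\gamma(\det Dw_0)+C\gamma(\kappa(w_0))$. It remains to bound $\int_A\gamma(\kappa(u))\d x$.

Let $\beta\coloneqq N(1-(N-1)/p)\in(0,1)$. For $0<s<1$, cover $\partial B_t$ by at most $Cs^{1-N}$ spherical caps $\Delta_i$ of radius $s$ with bounded overlap. Morrey's inequality gives
\[
\operatorname{diam}u(\Delta_i)\le Cs^{\beta/N}\|Du\|_{L^p(\Delta_i)} .
\]
Since $N/p>1$, we deduce from \eqref{eq:radius} that
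\begin{equation}\label{eq:minkowski}
|\{0<\kappa<s\}|\le C\sum_i\big(s+\operatorname{diam}u(\Delta_i)\big)^N\le Cs+CM^{N/p}s^\beta\le C(M)s^\beta .
\end{equation}
Where $\det Du\le\kappa(u)^{\beta/2}$, we have $\gamma(\kappa(u))\le C\gamma(\kappa(u)^{\beta/2})\le C\gamma(\det Du)$ by \eqref{eq:logs} and convexity. On the rest of $A$, we have $1\le\kappa(u)^{-\beta/2}\det Du$. Using \eqref{eq:area}, \eqref{eq:avoid} and \eqref{eq:logs}, we conclude that
\[
\int_A\gamma(\kappa(u))\d x\le CM+C\int_{B_7\setminus K}\kappa^{-3\beta/4}\d\xi .
\]
The last integral is at most $C(M)$ by \eqref{eq:minkowski}.
\end{proof}

The second lemma does not involve the deformation. Let $Q\coloneqq[0,1]^{N-1}\times[1,2]$ and let $b$ be its centre. For integers $k\ge0$ and $i\in\Z^{N-1}\times\{0\}$, set
\[
Q_{k,i}\coloneqq2^{-k}(Q+i),\qquad b_{k,i}\coloneqq2^{-k}(b+i),\qquad r_k\coloneqq2^{-k}/32 .
\]
These cubes tile $\{0<x_N\le2\}$, and $B(b_{k,i},8r_k)\subset\subset Q_{k,i}$. We put
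\[
P_s\coloneqq\{x_N>0\}\setminus\bigcup_{k,i}\overline{B(b_{k,i},sr_k)},\qquad \ell(x)\coloneqq\min\{x_N,1\}.
\]

\begin{lemma}[Immersion of the punctured half-space]\label{lem:immersion}
There are $R>0$ and a smooth map $\iota\colon P_{1/2}\to\R^N$ with $\det D\iota>0$ such that $\iota-\id$ is $\Z^{N-1}$-periodic in $x'$, vanishes for $x_N\ge2$, and
\begin{equation}\label{eq:iota}
|\iota-\id|+|\ell D\iota|+|(\ell D\iota)^{-1}|+\ell^2|D^2\iota|\le R\qquad\text{in }P_{1/2}.
\end{equation}
\end{lemma}

Thus $\iota$ magnifies each punctured cube to unit size, while moving points by a bounded amount. The lemma is proved in the Appendix.

\begin{proof}[Proof of Theorem \ref{thm:cutoff}]
\textbf{Step 1 (Straightening the boundary).}
Let $\chi\colon\T\times(-a_0,a_0)\to B_1$ be an orientation-preserving tubular neighbourhood of $\partial G$ that maps $\{x_N>0\}$ into $H$. We regard $\chi$ as periodic in $x'$. For a large integer $m$, set $\chi_m\coloneqq\chi(\cdot/m)$ and $\Sigma\coloneqq\{|x_N|<R+4\}$.

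Fix $m$. By Lemma \ref{lem:uniform}, for large $n$ the relation $\chi_m\circ y=u_n\circ\chi_m$ defines a map $y$ on $\Sigma$ that is close to the identity. It is locally of class $\A$, the difference $y-\id$ is $m\Z^{N-1}$-periodic, and $\delta\coloneqq\|y-\id\|_\infty$ tends to zero as $n\to\infty$. By periodicity and the assumption on the energies, for large $n$,
\begin{equation}\label{eq:localM}
\int_{\Sigma\cap\{|x'-a'|<R+N\}}\Theta(Dy)\d x\le CM\qquad\text{for all }a'\in\R^{N-1}.
\end{equation}
Here and below, the constants do not depend on $m$ or $n$.

\textbf{Step 2 (Pull-back).}
By \eqref{eq:iota} and the inverse function theorem, there are $\varrho,\delta_0>0$ such that the following holds for every $x\in P_1$. The ball $B(x,2\varrho\ell(x))$ lies in $P_{1/2}$, the map $\iota$ is injective on it, and $\iota(B(x,\varrho\ell(x)))\supset B(\iota(x),\delta_0)$. Let $\delta<\delta_0/2$. For almost every $x\in P_1$ with $x_N<3$, define $\tilde y(x)$ as the unique point of $B(x,\varrho\ell(x))$ such that
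\[
\iota(\tilde y(x))=y(\iota(x)).
\]
Locally, $\tilde y$ is the composition of $y\circ\iota$ with a smooth inverse of $\iota$. So it is locally of class $\A$, and
\[
|\tilde y(x)-x|\le C\delta\,\ell(x),\qquad
D\tilde y(x)=\big[\ell(x)D\iota(\tilde y(x))\big]^{-1}Dy(\iota(x))\,\big[\ell(x)D\iota(x)\big].
\]
Both matrices in brackets stay in a compact subset of $\rnp$. Hence $\Theta(D\tilde y)\le C\,\Theta(Dy)\circ\iota$. Each set $Q_{k,i}\cap P_1$ is covered by a bounded number of balls on which $\iota$ is injective with $\det D\iota\ge c2^{kN}$. Changing variables and using \eqref{eq:localM}, we find
\begin{equation}\label{eq:cell}
\int_{Q_{k,i}\cap P_1}\Theta(D\tilde y)\d x\le CM|Q_{k,i}| .
\end{equation}
The same bound holds on the unit cubes of $\{2<x_N<3\}$. For small $\delta$, we also have $\tilde y=y$ in $\{5/2<x_N<3\}$.

\textbf{Step 3 (Filling the punctures).}
For small $\delta$, Lemma \ref{lem:fill} applies, with $CM$ in place of $M$, to each of the maps
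\[
x\mapsto\big(\tilde y(b_{k,i}+r_kx)-b_{k,i}\big)/r_k .
\]
We replace $\tilde y$ in $B(b_{k,i},8r_k)$ by the rescaled filling, making the same choice in cubes that differ by a period. The resulting map $z$ is locally of class $\A$ in $\{0<x_N<3\}$ and satisfies
\begin{equation}\label{eq:z}
|z(x)-x|\le Cx_N,\qquad \int_{Q_{k,i}}\Theta(Dz)\d x\le C(M)|Q_{k,i}| .
\end{equation}
We extend $z$ by the identity to $\{x_N\le0\}$. By \eqref{eq:z}, the extension is locally in $W^{1,p}$.

\textbf{Step 4 (Admissibility across the hyperplane).}
Let $\eta$ be smooth and nondecreasing, with $\eta=0$ on $(-\infty,1]$ and $\eta=1$ on $[2,\infty)$. Put $\eta_h(x)\coloneqq\eta(x_N/h)$ and $z_h(x',s)\coloneqq z(x',hs)$. The vector $(\cof Dz)e_N$ involves only derivatives in $x'$. Therefore
\begin{align*}
\mu_z(\varphi(1-\eta_h),g)={}&-\int(1-\eta_h)\,g(z)\cdot(\cof Dz)D\varphi\d x\\
&+\int_1^2\!\!\int_{\R^{N-1}}\eta'(s)\,\varphi(x',hs)\,g(z_h)\cdot(\cof Dz_h)e_N\d x'\d s .
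\end{align*}
As $h\to0$, the first term tends to
\[
\int_{\{x_N<0\}}\varphi\dv g\d x-\int_{\{x_N=0\}}\varphi\,g_N\d x' .
\]
By \eqref{eq:z}, the maps $z_h$ are bounded in $W^{1,p}$ on bounded parts of $\{1<s<2\}$ and converge uniformly to $(x',0)$. Hence $(\cof Dz_h)e_N\wk e_N$, and the second term tends to $\int_{\{x_N=0\}}\varphi g_N\d x'$. We obtain
\[
\mu_z(\varphi,g)=\lim_{h\to0}\mu_z(\varphi\eta_h,g)+\int_{\{x_N<0\}}\varphi\dv g\d x .
\]
In setting (C), this is nonnegative for $\varphi\ge0$ and $g\in\V_+$. In setting (Y), $\det Dz\le C\Theta(Dz)$ is locally integrable, and \eqref{eq:div} follows by dominated convergence. So $z$ is locally of class $\A$ in $\{x_N<3\}$.

\textbf{Step 5 (Conclusion).}
Set $L\coloneqq\chi_m(\{0<x_N<3\})$. Define $z_n$ on $L$ by $z_n\circ\chi_m=\chi_m\circ z$, which is possible for large $m$ by \eqref{eq:z}. Put $z_n\coloneqq\id$ in $B_1\setminus H$ and $z_n\coloneqq u_n$ in $H\setminus L$. By locality, $z_n\in\A(B_1)$. One period of the layer has volume $3m^{N-1}$, so
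\[
\int_L\Theta(Dz_n)\d x\le C(M)\,m^{N-1}m^{-N}.
\]
It suffices to choose $m$ large in terms of $M$ and $\eps$.
\end{proof}

\subsection{Relaxation}

\begin{proof}[Proof of Theorem \ref{thm:relax}]
We write $QW$ for $Q_\A W$.

\textbf{Step 1 (Lower bound).}
We use the blow-up method of Fonseca and M\"uller \cite{fm}. Passing to a subsequence, we may assume that $I(y_j)$ converges to the lower limit and that $W(Dy_j)\leb$ converges weakly-$*$ to a measure $\nu$. Almost every $a\in\Omega$ is a point of $L^p$-differentiability of $y$ at which $r^{-N}\nu(a+r\,\cdot)$ converges weakly-$*$ to $\theta\leb$, where $\theta\coloneqq\frac{\mathrm d\nu}{\mathrm d\leb}(a)<\infty$. Fix such a point and let $F\coloneqq Dy(a)$. A diagonal argument gives $r_n\to0$ and $j_n\to\infty$ such that the maps $v_n\coloneqq(y_{j_n}(a+r_n\,\cdot)-y(a))/r_n$ have bounded energy on $B_1$ and satisfy
\[
v_n\wk Fx\ \text{ in }W^{1,p}(B_1;\R^N),\qquad W(Dv_n)\leb\overset{*}{\wk}\theta\leb .
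\]

We claim that $\det F>0$. Take $g(\xi)=(\arctan\xi_1)e_1$ and a nonzero $\varphi\ge0$. By \eqref{eq:subdiv},
\[
0\le\int\varphi\,(\dv g)(v_n)\det Dv_n\d x\le\mu_{v_n}(\varphi,g)\longrightarrow\det F\int\varphi\,(\dv g)(Fx)\d x .
\]
If $\det F\le0$, then $\det Dv_n\to0$ in measure on $\{\varphi>0\}$. This contradicts the energy bound, by \eqref{eq:gamma}.

Thus $\det Dy>0$ almost everywhere, and $y\in\Cp(\Omega)$ because $\mu_{y_j}\to\mu_y$. In setting (Y), the Jacobians are equi-integrable by \eqref{eq:super}. Then $y\in\Yp(\Omega)$, since \eqref{eq:div} is preserved under weak convergence with equi-integrable Jacobians \cite[Theorem 4]{mueller}.

Apply Theorem \ref{thm:cutoff} to $u_n\coloneqq F^{-1}v_n$ with $H=G$. By Lemma \ref{lem:envelope},
\[
|G|\,QW(F)\le\int_GW(FDz_n)\d x\le\int_GW(Dv_n)\d x+C(F)\eps .
\]
Letting $n\to\infty$ and then $\eps\to0$ gives $QW(Dy(a))\le\theta$. Integration over $a$ proves (i).

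\textbf{Step 2 (Local replacement).}
Let $v\in\A(\Omega)$ with $\Theta_*(Dv)\in L^1(\Omega)$, let $U\subset\Omega$ be open, and let $\eps>0$. We claim that there are $\hat v\in\A(\Omega)$, equal to $v$ outside a compact subset of $U$, and a compact set $V\subset U$ such that
\begin{equation}\label{eq:claim}
\|\hat v-v\|_{L^p}\le\eps,\qquad\int_VW(D\hat v)\d x\le\int_UQW(Dv)\d x+\eps,\qquad\int_{U\setminus V}\Theta_*(D\hat v)\d x\le\eps .
\end{equation}

Fix $\eta\in(0,1)$. Let $a\in U$ be a point of $L^p$-differentiability of $v$ and a Lebesgue point of $\Theta_*(Dv)$ and $QW(Dv)$, with $F\coloneqq Dv(a)\in\rnp$. Along any sequence $r\to0$, the maps $F^{-1}(v(a+r\,\cdot)-v(a))/r$ satisfy the hypotheses of Theorem \ref{thm:cutoff} with $\gamma_*$ in place of $\gamma$. We apply it with $H=B_1\setminus\overline G$ and obtain a collar $L_a$. For all small $r$, we can modify $v$ in the compact set $a+r\,\overline{G\cup L_a}$, staying in $\A$, so that it has gradient $F$ in $a+rG$ and $\Theta_*$-energy at most $\eta r^N$ in $a+rL_a$. By Lemma \ref{lem:envelope}, a further modification inside $a+rG$ makes the $W$-energy in this set at most
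\[
(QW(F)+\eta)|G|r^N\le\int_{a+rG}QW(Dv)\d x+2\eta|G|r^N .
\]

By Vitali's covering theorem, there are finitely many disjoint sets $a_i+r_i\overline{G\cup L_{a_i}}\subset U$ of this kind, with $r_i\le\eta$, such that $\Theta_*(Dv)$ has integral at most $\eta$ on the rest of $U$. Let $\hat v$ result from these modifications and let $V\coloneqq\bigcup_i(a_i+r_i\overline G)$. We have $\sum_ir_i^N\le|\Omega|/|G|$, and Poincar\'e's inequality gives $\|\hat v-v\|_{L^p}\le C\eta\|D\hat v-Dv\|_{L^p}$. So \eqref{eq:claim} holds for small $\eta$.

\textbf{Step 3 (Upper bound).}
If $I^*(y)=\infty$, the constant sequence works. Otherwise $\Theta_*(Dy)\in L^1$ by Lemma \ref{lem:envelope}. Fix $\eps>0$ and put $\eps_k\coloneqq2^{-k}\eps$, $v_0\coloneqq y$, $U_1\coloneqq\Omega$. Let $v_k$ and $V_k$ be given by Step 2 applied to $v_{k-1}$, $U_k$, $\eps_k$, and set $U_{k+1}\coloneqq U_k\setminus V_k$. Since $\Theta_*\ge1$ and $QW\le C\Theta_*$, \eqref{eq:claim} yields
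\[
|U_{k+1}|\le\eps_k,\qquad \int_{V_{k+1}}W(Dv_{k+1})\d x\le C\eps_k .
\]
For $l\ge k\ge1$, we thus have $v_l=v_k$ outside $U_{k+1}$ and $\int_{U_{k+1}}\Theta_*(Dv_l)\d x\le C\eps_k$. Hence $(v_k)$ converges in $W^{1,p}$ to a map $y^\eps$ that equals $v_k$ on $V_k$. In setting (Y), the Jacobians also converge in $L^1$. It follows that $y^\eps\in\A(\Omega)$ and $y^\eps-y\in W^{1,p}_0$, and that
\[
\|y^\eps-y\|_{L^p}\le\eps,\qquad I(y^\eps)\le I^*(y)+C\eps .
\]
By coercivity, $y^\eps\wk y$ as $\eps\to0$. Together with (i), this proves (ii).

\textbf{Step 4 (Lower semicontinuity).}
Let $y_j\wk y$ with $I^*(y_j)$ bounded. By Step 3, there are $\hat y_j\in\A(\Omega)$ with $\|\hat y_j-y_j\|_{L^p}\le1/j$ and $I(\hat y_j)\le I^*(y_j)+1/j$. Then $\hat y_j\wk y$, and (i) gives $y\in\A(\Omega)$ and $I^*(y)\le\liminf I^*(y_j)$. If $W=QW$, then $I=I^*$. Conversely, if $I$ is lower semicontinuous, (ii) applied to $y(x)=Fx$ gives $W(F)\le QW(F)$.
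\end{proof}

\subsection{Existence of minimizers}

\begin{theorem}[Existence of minimizers]\label{thm:existence}
Assume \eqref{eq:gamma}--\eqref{eq:growth} and either \emph{(Y)} or \emph{(C)}. Let $\Omega$ be a Lipschitz domain, let $\Gamma\subset\partial\Omega$ have positive $\mathcal H^{N-1}$-measure, and let $\Lambda$ be a bounded linear functional on $W^{1,p}(\Omega;\R^N)$. Let $y_0\in\A(\Omega)$ with $I(y_0)<\infty$, and set $\A_0\coloneqq\{y\in\A(\Omega):y=y_0\text{ on }\Gamma\}$. Then
\[
\inf_{\A_0}(I-\Lambda)=\min_{\A_0}(I^*-\Lambda).
\]
In particular, if $W$ is $\A$-quasiconvex, then $I-\Lambda$ has a minimizer in $\A_0$.
\end{theorem}

\begin{proof}
By \eqref{eq:growth} and Poincar\'e's inequality, a minimizing sequence for $I-\Lambda$ has a weakly converging subsequence. By Theorem \ref{thm:relax}(i), its limit $y$ lies in $\A_0$ and satisfies $(I^*-\Lambda)(y)\le\inf(I-\Lambda)$. Part (ii) gives $\inf(I-\Lambda)\le\inf(I^*-\Lambda)$.
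\end{proof}

Several models supply weak convergence of the Jacobians along sequences of bounded energy. For this notion of convergence, we can characterize lower semicontinuity without \eqref{eq:log}. For $\phi\in\mathcal T_{\Cp}(F)$, the number
\[
\cav(\phi)\coloneqq\det F-\fint_{B_1}\det D\phi\d x\ge0
\]
is the volume of the cavities per unit reference volume.

\begin{definition}[Stable quasiconvexity]\label{def:stable}
The density $W$ is \emph{stably quasiconvex} if
\[
W(F)\le\liminf_{k\to\infty}\fint_{B_1}W(D\phi_k)\d x
\]
whenever $F\in\rnp$, $\phi_k\in\mathcal T_{\Cp}(F)$ and $\cav(\phi_k)\to0$.
\end{definition}

Polyconvex densities are stably quasiconvex by Jensen's inequality.

\begin{theorem}[Weakly converging Jacobians]\label{thm:stable}
Assume \eqref{eq:gamma}--\eqref{eq:super}. Then $W$ is stably quasiconvex if and only if $I(y)\le\liminf I(y_j)$ for all $y_j,y\in\Cp(\Omega)$ with
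\[
y_j\wk y\ \text{ in }W^{1,p},\qquad \det Dy_j\wk\det Dy\ \text{ in }L^1 .
\]
\end{theorem}

\begin{proof}
Let $\lambda>0$. By \eqref{eq:super}, for a suitable constant $c_\lambda$ the density $W_\lambda\coloneqq W-\lambda\det+c_\lambda$ is nonnegative and satisfies \eqref{eq:growth}. Set
\[
S_\lambda(F)\coloneqq Q_{\Cp}W_\lambda(F)+\lambda\det F-c_\lambda=\inf_{\phi\in\mathcal T_{\Cp}(F)}\Big\{\fint_{B_1}W(D\phi)\d x+\lambda\cav(\phi)\Big\}.
\]
Theorem \ref{thm:relax}(i) for $W_\lambda$ and the convergence of the Jacobians give $\int_\Omega S_\lambda(Dy)\d x\le\liminf I(y_j)$. We have $0\le S_\lambda\le W$, and $S_\lambda$ increases with $\lambda$. Test maps $\phi_\lambda$ that are optimal up to $1/\lambda$ satisfy $\lambda\cav(\phi_\lambda)\le W(F)+1/\lambda$, so $\cav(\phi_\lambda)\to0$ as $\lambda\to\infty$. If $W$ is stably quasiconvex, it follows that $S_\lambda\uparrow W$. Monotone convergence gives lower semicontinuity.

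For the converse, let $\phi_k$ be as in Definition \ref{def:stable}, with bounded energies. Cover all of $\Omega$ but a set of measure at most $1/k$ by finitely many disjoint balls of radius at most $1/k$. Let $y_k$ be a rescaled copy of $\phi_k$ in each ball and equal to $Fx$ elsewhere. Then $y_k\wk Fx$. The Jacobians are equi-integrable and have mean $\det F-\cav(\phi_k)$ on each ball, so they converge weakly to $\det F$. Finally, $I(y_k)=|\Omega|\fint W(D\phi_k)+o(1)$, which gives the required inequality.
\end{proof}

\begin{remark}[Cavitation with surface energy]
In the model of \cite{ms}, admissible maps satisfy (INV), so they lie in $\Cp$ by Remark \ref{rem:inv}. The surface energy forces the weak convergence of the Jacobians along minimizing sequences. Hence, under \eqref{eq:gamma}--\eqref{eq:super}, stable quasiconvexity can replace polyconvexity in the existence theorem of \cite{ms}.
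\end{remark}

\section{Quasistatic setting}\label{sec:quasistatic}

We now apply these results to the magnetoelastic model of \cite{bresciani}. In this section $\Omega$ is a Lipschitz domain.

\subsection{The quasistatic model}
A state is a pair $q=(y,m)$, where $y\in\Yp(\Omega)$ and $m\in W^{1,2}(\Omega^y;\R^N)$ is a magnetization on the topological image $\Omega^y$ of $\Omega$. The saturation constraint requires $z(q)\coloneqq(m\circ y)\det Dy$ to take values in $\mathbb S^{N-1}$. The total energy is
\begin{align*}
\mathcal F(t,q)\coloneqq{}&\int_\Omega\big(W(Dy,z(q))+h(\det Dy)\big)\d x+\int_{\Omega^y}|Dm|^2\d\xi+\frac12\int_{\R^N}|Du_m|^2\d\xi\\
&-\mathcal L(t,q)+\int_\Gamma|y-y_\Gamma(t)|^p\d\mathcal H^{N-1}.
\end{align*}
Here $u_m$ is the stray-field potential, $\Gamma\subset\partial\Omega$ has positive measure, and $\mathcal L$ is the work of body forces, surface forces and an applied magnetic field. As in \cite[Section 4]{bresciani}, these loads and the datum $y_\Gamma$ are absolutely continuous on $[0,T]$ with values in $L^{p'}$, $L^{p'}$, $L^2$ and $L^p$, respectively. The dissipation distance is $\mathcal D(q,\hat q)\coloneqq\|z(q)-z(\hat q)\|_{L^1(\Omega)}$.

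A state $q$ is \emph{stable} at time $t$ if $\mathcal F(t,q)\le\mathcal F(t,\hat q)+\mathcal D(q,\hat q)$ for all states $\hat q$. An \emph{energetic solution} is an evolution $t\mapsto q(t)$ that is stable at all times, has integrable power, and satisfies
\[
\mathcal F(t,q(t))+\mathrm{Var}_{\mathcal D}(q;[0,t])=\mathcal F(0,q(0))+\int_0^t\partial_t\mathcal F(\tau,q(\tau))\d\tau .
\]

The functions $W\colon\rnp\times\mathbb S^{N-1}\to[0,\infty)$ and $h\colon(0,\infty)\to[0,\infty)$ are continuous. We assume the following.
\begin{enumerate}[(i)]
\item \textbf{Growth:} $W(\cdot,z)$ satisfies \eqref{eq:growth} uniformly in $z$, where $\gamma$ satisfies \eqref{eq:gamma} and \eqref{eq:super}, and $s(\gamma(s)+h(s))\to+\infty$ as $s\to0^+$.
\item \textbf{Coupling of lower order:} $\sup_{z,\hat z}|W(F,z)-W(F,\hat z)|=o(\Theta(F))$ as $\Theta(F)\to\infty$.
\item \textbf{Quasiconvexity:} either every $W(\cdot,z)$ is stably quasiconvex, or \eqref{eq:log} holds and every $W(\cdot,z)$ is $\Yp$-quasiconvex.
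\end{enumerate}

\subsection{Existence of energetic solutions}

\begin{theorem}[Existence of energetic solutions]\label{thm:energetic}
Under \emph{(i)--(iii)}, the functional $\mathcal F(t,\cdot)$ has a minimizer for every $t\in[0,T]$. For every state $q^0$ that is stable at time zero, there is an energetic solution with $q(0)=q^0$.
\end{theorem}

\begin{proof}
By (i), the elastic density satisfies the coercivity assumption of \cite{bresciani} up to an additive constant. The compactness theorem of \cite[Section 3]{bresciani} states that every sequence $(q_n)$ of bounded energy has a subsequence converging to a state $q$ in such a way that
\begin{equation}\label{eq:conv}
y_n\wk y\ \text{in }W^{1,p},\qquad \det Dy_n\to\det Dy\ \text{in }L^1,\qquad z(q_n)\to z(q)\ \text{in }L^1 .
\end{equation}
The existence proofs in \cite[Sections 3--4]{bresciani} use polyconvexity only to obtain lower semicontinuity of the elastic term along such sequences. So it suffices to prove this property here.

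The term with $h$ is lower semicontinuous by Fatou's lemma. Let $\eta>0$. By (ii) and uniform continuity on the compact sublevel sets of $\Theta$,
\begin{equation}\label{eq:freeze}
|W(F,z)-W(F,\hat z)|\le\eta\,\Theta(F)+C_\eta|z-\hat z| .
\end{equation}
Choose a sphere-valued map $\bar z$ with $C_\eta\|z(q)-\bar z\|_{L^1}\le\eta$ that is constant on each of finitely many disjoint open sets covering almost all of $\Omega$. On each of these sets, Theorem \ref{thm:stable} or Theorem \ref{thm:relax} applies by (iii). Thus
\[
\int_\Omega W(Dy,\bar z)\d x\le\liminf_{n\to\infty}\int_\Omega W(Dy_n,\bar z)\d x .
\]
By \eqref{eq:conv}, \eqref{eq:freeze} and the energy bound, we may replace $\bar z$ by $z(q)$ on the left and by $z(q_n)$ on the right, with an error of at most $C\eta$. Letting $\eta\to0$ completes the proof.
\end{proof}

\section*{Appendix: Immersion of the punctured half-space}

We use the relative $h$-principle for immersions of open manifolds, which goes back to Hirsch and Po\'enaru and in this generality to Gromov; see \cite[Section 7.2]{em}. A \emph{formal immersion} between $N$-dimensional manifolds is a continuous map $f$ covered by a bundle map $\mathbf F$ that is an isomorphism on each tangent space.

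\begin{theoremA}
Let $V$ and $Z$ be $N$-dimensional manifolds without boundary. Let $E\subset V$ be closed, and suppose that each component of $V\setminus E$ contains a ray that is proper in $V$. Let $(f,\mathbf F)$ be a formal immersion of $V$ into $Z$ such that $f$ is smooth and $\mathbf F=Df$ near $E$. Then $(f,\mathbf F)$ is homotopic to $(\tilde f,D\tilde f)$ for a smooth immersion $\tilde f$, through formal immersions that are fixed near $E$.
\end{theoremA}

Our manifolds are open subsets of $\T\times\R$ or $\R^N$, so $\mathbf F$ is a matrix field.

\begin{proof}[Proof of Lemma \ref{lem:immersion}]
\textbf{Step 1 (A self-similar block).}
Apply Theorem A with $V=\T\times\R$, $Z=\R^N$, $E=\emptyset$, constant $f$, and $\mathbf F$ equal to the identity matrix. We obtain an immersion $e\colon\T\times\R\to\R^N$ such that $De$ is homotopic to a constant in $\rnp$. The map $x\mapsto e(2x)$ has the same property.

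Now take $V=(\T\times\R)\setminus\{b\}$ and $E=\{x_N\le1\}\cup\{x_N\ge2\}$. The set $V\setminus E$ is connected and contains a ray tending to the puncture $b$. Since both differentials are null-homotopic, there is a formal immersion that agrees with $e$ near $\{x_N\ge2\}$ and with $e(2\,\cdot)$ near $\{x_N\le1\}$. Theorem A gives an orientation-preserving immersion $\psi\colon V\to\R^N$ with
\[
\psi(x)=e(x)\ \text{ near }\{x_N=2\},\qquad \psi(x)=e(2x)\ \text{ near }\{x_N=1\}.
\]
The set $X\coloneqq(\T\times[1,2])\setminus B(b,1/64)$ is compact. Fix $\lambda>0$ so large that, with $\mathrm{Id}$ the identity matrix,
\begin{equation}\tag{A.1}\label{eq:lambda}
\det(s\,\mathrm{Id}+\lambda D\psi)>0\quad\text{on }X\quad\text{for all }s\in[0,1].
\end{equation}

\textbf{Step 2 (The first layer).}
By \eqref{eq:lambda}, the map $x\mapsto x+\lambda e(2x)$ is an immersion into $\T\times\R$ near $\{x_N=1\}$. There its differential is homotopic in $\rnp$ to $De(2\,\cdot)$, hence to a constant. Let $\zeta$ be smooth, equal to one near $1$ and to zero near $2$. Then $f(x)\coloneqq x+\lambda\zeta(x_N)e(2x)$ is covered by a formal immersion that equals $Df$ near $\{x_N=1\}\cup\{x_N=2\}$.

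We apply Theorem A on a slight enlargement of the punctured slab $(\T\times[1,2])\setminus\{b\}$, with $Z=\T\times\R$. The resulting immersion is homotopic to $f$ relative to the two boundary tori. It therefore has the form $x\mapsto x+\psi_0(x)$, where $\psi_0$ takes values in $\R^N$, vanishes near $\{x_N=2\}$, and equals $\lambda e(2x)$ near $\{x_N=1\}$.

\textbf{Step 3 (Assembly).}
Regarding all maps as periodic in $x'$, define on $P_{1/2}$
\[
\iota(x)\coloneqq\begin{cases}
x,&x_N\ge2,\\
x+\psi_0(x),&1\le x_N\le2,\\
x+\lambda\psi(2^kx),&2^{-k}\le x_N\le2^{1-k},\ k\ge1 .
\end{cases}
\]
For $k\ge0$, the two formulas that meet at $\{x_N=2^{-k}\}$ both reduce to $x+\lambda e(2^{k+1}x)$ near that hyperplane. So $\iota$ is smooth. In the layer with index $k\ge1$, we have $\ell\in[2^{-k},2^{1-k}]$, $2^kx\in X$, and
\[
2^{-k}D\iota(x)=2^{-k}\mathrm{Id}+\lambda D\psi(2^kx),\qquad 4^{-k}D^2\iota(x)=\lambda D^2\psi(2^kx).
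\]
The bounds \eqref{eq:iota} now follow from \eqref{eq:lambda} and the compactness of $X$.
\end{proof}

\end{document}
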